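# Twisted Whittaker sheaves and Lusztig's quantum group over $\mathbb Z[v,v^{-1}]$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gaitsgory proved Lurie's conjecture, which identifies twisted Whittaker sheaves on the affine Grassmannian with representations of the dual quantum group, when the parameter is not a root of unity. We prove it as an equivalence of braided monoidal categories for every parameter, with integral and modular coefficients.

## 1. Introduction

### 1.1. Notation

Let $G$ be an almost simple complex group with opposite Borel subgroups $B=TN$ and $B^-=TN^-$. Write $\Lambda\supset\Lambda^+$ for the coweights and dominant coweights, $\alpha_i$ for the simple *coroots*, and $\rho$ for the half-sum of the positive coroots. Roots are denoted $\beta$, and simple roots $\beta_i$. Put
$$\lambda\cdot\mu=\sum_{\beta>0}\langle\beta,\lambda\rangle\langle\beta,\mu\rangle,\qquad |\lambda|=\sum_{\beta>0}\langle\beta,\lambda\rangle,$$
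$$R=\mathbb Z[v^{\pm1}],\qquad \mathbb K=\mathbb Q(v),\qquad v_i=v^{\alpha_i\cdot\alpha_i/2}.$$
For short $\alpha_i$, the element $v_i=v^{h^\vee}$ is the usual parameter $q$.

Let $\dot U$ be Lusztig's modified divided-power $R$-form of the quantum group of $\check G$ [Lu]. The operator $K_i$ acts on weight $\mu$ by $v^{\alpha_i\cdot\mu}$, and the coproduct is
$$E_i\mapsto E_i\otimes1+K_i\otimes E_i,\qquad F_i\mapsto F_i\otimes K_i^{-1}+1\otimes F_i.\tag{1}$$
Write $V_\lambda$ for the simple $\dot U_{\mathbb K}$-module of highest weight $\lambda$.

Throughout, $k$ is a commutative Noetherian $R$-algebra of finite global dimension. Let $\mathrm{Rep}_k$ be the category of unital $\dot U_k$-modules that are finitely generated over $k$. We use the standard braiding, inverse to that of [Lu, §32.1]. On vectors of weights $\mu,\mu'$ it has the form
$$m\otimes m'\mapsto v^{\mu\cdot\mu'}m'\otimes m+(\text{terms with $m$ lowered and $m'$ raised}).\tag{2}$$

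Let $\mathrm{Whit}_k\subset\mathrm{DWhit}_k$ be the abelian and derived categories of $v$-twisted Whittaker sheaves with coefficients in $k$. They are the Betti versions of the categories of [Ga1], and are defined in §2.

### 1.2. Previous results

* For irrational twisting $c$, Gaitsgory [Ga1, Theorem 3.11] identified twisted Whittaker D-modules with the factorizable sheaves of [BFS]. This proves Lurie's conjecture [Ga1, Conjecture 0.4], including its compatibility with fusion, when $q$ is not a root of unity.
* Campbell, Dhillon and Raskin [CDR] identified the Whittaker category with the Kazhdan–Lusztig category of $\check G$ at *good* levels. A rational level is good if its denominator is prime to the bad primes. Their equivalence is in characteristic zero and does not address fusion.
* Building on [Ly, Ga2], Gaitsgory and Lysenko [GL] identified Hecke eigenobjects in the Whittaker category with modules over the *small* quantum group. Yang [Ya] treated affine flags and the *mixed* quantum group. Both work in characteristic zero, with restrictions on $q$. For the related duality of affine Hecke categories see [DLYZ].
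* The untwisted case is the geometric Casselman–Shalika equivalence [FGV]. For modular and general coefficients see [MV, BGMRR, Sa].

### 1.3. The result

**Theorem.** *For every $G$ and $k$ as above, fusion makes $\mathrm{Whit}_k$ a braided monoidal category, and there is a braided monoidal equivalence*
$$\Phi:\mathrm{Whit}_k\xrightarrow{\ \sim\ }\mathrm{Rep}_k .$$
*It commutes with extension of scalars, and takes standard and costandard sheaves to Weyl and dual Weyl modules. Moreover $\mathrm{DWhit}_k\simeq D^b(\mathrm{Rep}_k)$.*

**Corollary.** *For every $c\in\mathbb C$, the finite-length part of the D-module category $\mathrm{Whit}^c_x$ of [Ga1, §2] is equivalent to $\mathrm{Rep}_{\mathbb C}$ at $v=e^{2\pi ic}$.*

To my knowledge, three things are new:

1. The equivalence with Lusztig's quantum group respects fusion and braiding at roots of unity.
2. The order of the root of unity is arbitrary, so the levels excluded in [CDR] are covered.
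3. The quantum equivalence holds over $\mathbb Z[v^{\pm1}]$ and over fields of every characteristic.

Compatibility with fusion is proved in its topological, braided form. We do not treat non-holonomic D-modules with moving marked points, which [Ga1] allows at irrational $c$.

### 1.4. Method

As in [Ga2], integration over Zastava spaces gives two functors $J_!$ and $J_*$. At roots of unity they differ, and this is where the argument of [Ga1] stops. We show that they nevertheless have the same vanishing cycles $\Phi$ (§4). The functor $J_!$ supplies the divided powers of $E_i$, and $J_*$ supplies those of $F_i$ (§5). Fusion shows that the lattices in the image of $\Phi$ are closed under tensor product (§6). The Steinberg module then forces every lattice to occur (§7).

The description of quantum group generators by arcs comes from [FW, BFS, BM]. The passage from a fibre functor to an integral form is modelled on [MV].

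We may assume that $G$ is adjoint. For other $G$, both sides are the full monoidal subcategories singled out by $\pi_1(G)\subset\pi_1(G_{\rm ad})$. As usual, Plücker data for $G$ are defined componentwise, using a central extension by a torus with simply connected derived group.

## 2. Whittaker categories

### 2.1. Exponential sheaves

Sheaves are constructible complexes of $k$-modules in the analytic topology, and semialgebraically constructible over real bases. We use the Kirillov model [Ga3, §1.6], in which the exponential of a function is replaced by its graph.

Let $u$ be the coordinate on an auxiliary line $\mathbb C$. A complex on $Z\times\mathbb C$ is *negligible* if it is pulled back from $Z$. The quotient by negligible complexes inherits the perverse t-structure and the functors $f^*,f_*,f_!,f^!$. Put $\mathcal F*\mathcal G=\mathrm{sum}_!(\mathcal F\boxtimes\mathcal G)$, where the sum is taken in $u$.

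For complexes monodromic in $u$, set
$$\varphi(\mathcal F)=\mathrm{pr}_!(\mathcal F|_{\operatorname{Re}u\ge0}).$$
This is the vanishing cycle functor at $u=0$, or equivalently a fibre of the Fourier–Sato transform. It kills negligible complexes, is t-exact, and commutes with the four functors in $Z$. It satisfies $\varphi(\mathcal F*\mathcal G)=\varphi\mathcal F\boxtimes\varphi\mathcal G$, and the same holds with $\mathrm{sum}_*$ in place of $\mathrm{sum}_!$. See [KS, §§3.7, 10.3].

### 2.2. The global model

Take the curve $\mathbb P^1$, with coordinate $t$ on $\mathbb A^1=\mathbb C$. Let $\mathfrak W_n\to\mathbb C^n$ be the stack of [Ga1, §2.1]. It classifies marked points $x$, a $G$-bundle $\mathcal E$, and a generalized $\omega^\rho$-twisted $N$-reduction $\kappa$ with poles allowed at $x$. We require $\kappa$ to be nondegenerate at $\infty$. For $Y\subset\mathbb C^n$, write $\mathfrak W_Y$ for the preimage of $Y$.

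The poles minus the zeros of $\kappa$ form a $\Lambda$-valued divisor $D$. Away from $x$ its coefficients are sums of negative coroots; a nonzero such coefficient is a *defect*. Let $\mathfrak W_D$ be the locus with divisor $D$. If $D$ is dominant, it is supported on $x$, and there is a residue function $\chi:\mathfrak W_D\to\mathbb C$.

One can reglue $(\mathcal E,\kappa)$ at a point $y\notin x\cup\operatorname{supp}D$ by a loop $n$ in $N$. This lifts to the determinant line bundle $\mathcal P$ [Ga1, §2.3 and Lemma 2.4]. We let it translate $u$ by $\chi(n)$, the sum of the residues of the simple-root components of $n$.

Call the orbits of regluing at $\infty$ on $\mathfrak W_Y\times\mathbb C$ *leaves*. For dominant $D$, they are the level sets of $u-\chi$ in $\mathfrak W_D\times\mathbb C$. For other $D$, all of $\mathfrak W_D\times\mathbb C$ is one leaf; compare [FGV, §6.2]. Regluing at other points preserves leaves.

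The group $\mathbb G_m$ acts by rescaling $\kappa$ through $\rho$, so that $\chi$ has weight one, and by rescaling $u$. Twisted sheaves are sheaves for the gerbe attached to $\mathcal P$ and $v\in k^\times$. The choice between $\mathcal P$ and $\mathcal P^{-1}$ is fixed in (4).

**Definition.** $\mathrm{DWhit}_Y$ consists of the twisted $\mathbb G_m$-equivariant complexes on $\mathfrak W_Y\times\mathbb C$ with bounded poles whose cohomology sheaves are locally constant on leaves, modulo negligible complexes. For one marked point at $0$ we write $\mathrm{DWhit}_k$, and $\mathrm{Whit}_k$ for its heart.

The regluing groupoids are unions of smooth groupoids whose fibres are affine spaces. So local constancy on leaves is equivalent to equivariance, and the equivariant structure is unique. Both the $*$- and $!$-restrictions to loci of nondominant $D$ are negligible.

With no marked points, the *vacuum* $\mathcal F_\emptyset$ is the constant sheaf on the graph $u=\chi$ over $D=0$. We shift the perverse t-structure by a constant so that it lies in the heart.

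On $\mathfrak W_\lambda:=\mathfrak W_{\lambda\cdot0}$, Whittaker complexes are pulled back along $u-\chi$ from twisted complexes on $\mathbb C/\mathbb G_m$. Modulo negligible complexes, these are uniquely extensions by zero from $\mathbb C^\times/\mathbb G_m$. So each $\lambda\in\Lambda^+$ contributes one copy of $D^b(k\text{-mod})$.

Let $\Delta_\lambda,\nabla_\lambda$ be the $!$- and $*$-extensions of its rank one perverse generator. They are perverse because the embedding is affine [Ga1, §2.6], and they commute with extension of scalars. Each of the two families generates $\mathrm{DWhit}_k$, and
$$R\mathrm{Hom}(\Delta_\lambda,\nabla_\mu)=k^{\delta_{\lambda\mu}}.\tag{3}$$

### 2.3. The local model and external products

Let $I=t^{-\rho}I^+t^\rho$, where $I^+\subset G[[t]]$ is the preimage of $N$. Put $N_1=I\cap N((t))$. The character $\chi$ extends from $N_1$ to $I$. Let $\mathrm{DIW}$ be the category of twisted $I\rtimes\mathbb G_m$-equivariant complexes on $\mathrm{Gr}_G\times\mathbb C$, modulo negligible ones. The orbits that contribute are $It^\lambda=N_1t^\lambda$ with $\lambda\in\Lambda^+$. They give standard and costandard objects as above.

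Let $y$ be a further marked point, distinct from the others, with local coordinate $t-y$. Let $\mathfrak W_Y^y$ classify points of $\mathfrak W_Y$ with no defect at $y$, together with a trivialization of the $N$-structure on the formal disc at $y$. Regluing gives a map
$$a:\mathfrak W^y_Y\times^{N_1}\mathrm{Gr}_G\to\mathfrak W_{Y,y}.$$
For $\mathcal F\in\mathrm{DWhit}_Y$ and $M\in\mathrm{DIW}$, the complex $\mathcal F*M$ descends to the source of $a$. Define
$$\mathcal F\boxdot M=a_!(\mathcal F*M).$$
The point $y$ may move. By base change, these operations at distinct points commute.

The following lemma is known for D-modules [ABBGM, Ra]. We recall the argument in our setting.

**Lemma 2.1.** *The functor $M\mapsto\mathcal F_\emptyset\boxdot M$ is an equivalence $\mathrm{DIW}\to\mathrm{DWhit}_k$. After a constant shift, it preserves standard and costandard objects.*

*Proof.* We may restrict the source of $a$ to the open part $\mathfrak B$ with no defects. It classifies a point $(\mathcal E',\kappa')$ with divisor $-\rho\cdot y$, and a modification of $\mathcal E'$ at $y$. For dominant $\lambda$, the stabilizer of $t^\lambda$ in $N((t))$ lies in $N_1$. So the part of $\mathfrak B$ corresponding to $N_1t^\lambda$ maps isomorphically onto $\mathfrak W_\lambda$. Thus $a_!$ preserves standard objects and $a_*$ preserves costandard objects. By (3), it suffices to show $a_!=a_*$ on our complexes.

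Allowing $\kappa'$ further zeros gives $\mathfrak B\subset\overline{\mathfrak B}$, to which $a$ extends as an ind-proper map. The $*$-extension of our complex is equivariant for regluing at $\infty$. It is also equivariant for changing the modification by the first congruence subgroup at $y$.

At a boundary point, $\kappa'$ has an extra coefficient $\nu<0$ at some $y'$. Choose $i$ with $\langle\beta_i,\nu\rangle<0$, and split the $N$-structure over $\mathbb A^1$. Choose a one-form $f$ on $\mathbb A^1\setminus\{y'\}$ with a simple pole at $y'$ and zeros of high order at the other special points, including $y$ if $y\ne y'$. The root subgroup elements $x_{\beta_i}(sf)$, $s\in\mathbb C$, are automorphisms of $(\mathcal E',\kappa')|_{\mathbb A^1}$ that are trivial on the fibre at $y$.

Since $\operatorname{Res}_\infty f\neq0$, the two equivariances together translate $u$ while fixing the boundary point. So the restriction to the boundary is negligible. ∎

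## 3. Zastava spaces

Let $\mathrm{Conf}^\mu$ be the space, over $Y$, of $\Lambda$-valued divisors on $\mathbb C$ of degree $\mu$ whose coefficients away from $x$ are sums of negative coroots. Once poles are bounded, we view such a divisor as a configuration of *particles* of weights $-\alpha_i$. For $A\subset\mathbb C$, write $\mathrm{Conf}(A)$ for the divisors supported in $A$.

The Zastava space $Z^\mu$ classifies a point of $\mathfrak W_Y$ with a $B^-$-reduction $\sigma$ of the appropriate degree, transversal to $\kappa$ at $\infty$. It has maps
$$\mathfrak W_Y\xleftarrow{\ p\ }Z^\mu\xrightarrow{\ \pi\ }\mathrm{Conf}^\mu .$$
Let $Z^\nu_\emptyset$ be the version with no marked points, and $\mathring Z^\nu\subset Z^\nu_\emptyset$ the smooth open locus with no defects. We use the following facts from [Ga1]. They concern spaces and line bundles, so they do not depend on the sheaf theory.

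* **(Z1)** The map $\pi$ is affine, and Zastava spaces factorize over disjoint divisors. The bundle $p^*\mathcal P$ is the pullback of a factorizable determinant line bundle on $\mathrm{Conf}$. Over $\mathfrak W_\lambda$, the fibre of $\pi$ at $\mu\cdot0$ is $S^\lambda\cap S^{-,\mu}$, where $S^\lambda=N((t))t^\lambda$ and $S^{-,\mu}=N^-((t))t^\mu$. (Proposition 4.7, Lemma 4.9, §§5.2–5.3.)
* **(Z2)** On $(Z^\mu\times\mathring Z^\nu)_{\rm disj}$, the map $p$ is obtained from $p\circ\mathrm{pr}_1$ by regluing along the second divisor, by a loop with character $\chi\circ p\circ\mathrm{pr}_2$. (Proof of Proposition 4.13.)
* **(Z3)** The map $p$ is smooth for sufficiently antidominant $\mu$. (§5.2.)
* **(Z4)** Allowing $\sigma$ to have zeros gives an open embedding $\jmath:Z^\mu\hookrightarrow\overline Z^\mu$, and $\pi$ extends to an ind-proper map $\bar\pi$. (§§7.2, 7.4.) Saturating $\sigma$ identifies the boundary strata with $Z^{\mu-\nu}\times\mathrm{Conf}^\nu_\emptyset$, $\nu<0$.

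### 3.1. The twisting

Monic rational functions identify the Abel–Jacobi map on $\mathrm{Conf}^\mu$ with a constant map. This trivializes the determinant line bundle. In these trivializations, its factorization isomorphism is a constant $c(\mu,\nu)$ times the resultant
$$r(D,D')=\prod_{z,z'}(z-z')^{\pm2\,D_z\cdot D'_{z'}}.$$
The function $r$ is symmetric and bimultiplicative, so $c$ is a symmetric 2-cocycle on a lattice. It is therefore a coboundary, and we rescale the trivializations to make $c=1$.

We now regard twisted sheaves on $\mathrm{Conf}$ and $Z$ as ordinary sheaves. Factorization then involves the pullback $\Psi$ of a Kummer local system along $r$.

A continuous choice of real numbers $\theta(z,z')\equiv\arg(z-z')\pmod\pi$ gives a section $s_\theta$ of $\Psi$. We call this choice a *branch*. If $\theta$ is increased by $\pi$ on all pairs drawn from two subdivisors of degrees $\mu,\nu$, then
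$$s_\theta=v^{\mu\cdot\nu}s_{\theta+\pi}.\tag{4}$$
We fix the sign of the twisting so that the exponent is as written.

### 3.2. The two functors

Put $p^\dagger\mathcal F=p^*\mathcal F[-|\mu|]$ on $Z^\mu\times\mathbb C$. Since $\mathbb G_m$ acts trivially on $\mathrm{Conf}$, the direct images of this complex are monodromic in $u$. For $?\in\{!,*\}$ set
$$J_?\mathcal F=\varphi\,\pi_?\,p^\dagger\mathcal F,\qquad\Omega_?=J_?\mathcal F_\emptyset .$$
The complexes $\Omega_?$ are locally constant along translations of $\mathbb C$.

**Lemma 3.1.** *The functor $p^\dagger$ is t-exact on $\mathrm{DWhit}_k$. Over any $Y$, it commutes with $*$-extension from, and $!$-restriction to, locally closed loci stable under regluing. Over disjoint divisors, with the second also disjoint from $x$, there are isomorphisms*
$$\mathrm{add}^*J_?\mathcal F\simeq(J_?\mathcal F\boxtimes\Omega_?)\otimes\Psi.\tag{5}$$
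*They are associative, commutative in the $\Omega$-factors, and compatible with $J_!\to J_*$.*

*Proof.* By (Z2) and equivariance, on $(Z^\mu\times\mathring Z^\nu)_{\rm disj}$ the complex $p^\dagger\mathcal F$ becomes $(p^\dagger\mathcal F*p^\dagger\mathcal F_\emptyset)\otimes\Psi$. The second factor is a shifted rank one local system on a graph. Choosing $\nu$ so that (Z3) applies to $\mu+\nu$ reduces the first two assertions to smooth pullback.

The complement of $(Z^\mu\times\mathring Z^\nu)_{\rm disj}$ in $(Z^\mu\times Z^\nu_\emptyset)_{\rm disj}$ maps to nondominant loci. So both restrictions of $p^\dagger\mathcal F$ to it are negligible. Both direct images can thus be computed on the open part, and Künneth gives (5). The compatibilities follow from uniqueness of the equivariant structure. ∎

**Lemma 3.2.** *Let $j$ be the inclusion of the locus of distinct particles in $\mathrm{Conf}_\emptyset^{-n\alpha_i}$. On this component,*
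$$\Omega_!=j_!L[n],\qquad\Omega_*=j_*L[n],$$
*where $L$ has rank one and half-twist monodromy $-v_i^{\pm2}$. On the open locus, the map $\Omega_!\to\Omega_*$ is a unit times $(v_i-v_i^{-1})^n$.*

*Proof.* The fibre of $\mathring Z$ over $-m\alpha_i\cdot0$ is
$$\{a_mt^{-m}+\dots+a_1t^{-1}:a_m\ne0\},\qquad \chi=a_1.$$
For $m\ge2$ the coordinate $a_1$ is free, so the $!$-integral over the fibre is negligible. By (5), this gives the assertion about $j_!$. Verdier duality gives the assertion about $j_*$.

For $m=1$, the torus acts on the determinant line at $t^{-\alpha_i}$ by $\pm(\alpha_i\cdot\alpha_i)\beta_i$; compare [Ga1, Lemma 5.5]. So the sheaf on the fibre $\mathbb C^\times$ is a Kummer local system with monodromy $v_i^{\pm2}$. The vanishing cycles of its $!$- and $*$-extensions are free of rank one, and the map between them is $1-v_i^{\pm2}$ up to a unit. In particular $\Omega_?^{-\alpha_i}\simeq k[1]$.

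Now apply (5). The half-twist monodromy is the product of a Koszul sign and the factor $v^{\pm\alpha_i\cdot\alpha_i}$ from (4). ∎

## 4. The fibre functor

For a locally closed semialgebraic $A\subset\mathbb C$ containing the marked points, put
$$H_?(A)=\bigoplus_\mu R\Gamma_c(\mathrm{Conf}^\mu(A),J_?\mathcal F).$$
Over a base $Y$, this means the $!$-direct image to $Y$. We repeatedly use that a locally constant complex on a half-open interval has zero compactly supported cohomology.

**Lemma 4.1 (excision).** *Let $A'\subset A$ be open or closed and contain the marked points. Suppose $A\setminus A'\subset\mathbb R^2$ is a product, one of whose factors is a half-open interval. Then extension by zero, respectively restriction, identifies $H_?(A')$ with $H_?(A)$.*

*Proof.* The complement of $\mathrm{Conf}(A')$ is stratified by the spaces $\mathrm{Conf}(A')\times\mathrm{Conf}_\emptyset^\nu(A\setminus A')$ with $\nu\neq0$. Project the second factor to configurations modulo translation in the half-open direction. The nonempty fibres are half-open intervals, and by (5) the complex is locally constant on them. ∎

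A *box* is a set $Q=[a,b)\times[c,d]$ containing the marked points in its interior. Excision identifies the complexes $H_?(Q)$ for all boxes. Define
$$\Phi(\mathcal F)=\bigoplus_\mu\Phi_\mu(\mathcal F)=H_!(Q).$$
This functor commutes with derived extension of scalars and with $*$-restriction in $Y$.

The next proposition replaces the cleanness theorem [Ga1, Theorem 4.11], which fails at rational $c$. Its proof is in the spirit of the local acyclicity arguments of [BG].

**Proposition 4.2.** *For any $\mathcal F\in\mathrm{DWhit}_Y$, the map $H_!(Q)\to H_*(Q)$ is an isomorphism.*

*Proof.* By (Z4), the cone is computed by compactly supported cohomology of $\jmath_*p^\dagger\mathcal F$ on the pieces
$$Z^{\mu-\nu}|_{\mathrm{Conf}(Q)}\times\mathrm{Conf}^\nu_\emptyset(Q)\times\{\operatorname{Re}u\ge0\},\qquad\nu<0.$$
We claim that on each boundary stratum $\Sigma=Z^{\mu-\nu}\times\mathrm{Conf}^\nu_\emptyset$, this complex is locally constant along translations of the second factor. Granting this, horizontal translation fibres $\mathrm{Conf}_\emptyset^\nu(Q)$ in half-open intervals, and the cone vanishes.

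Bound the poles, and choose an affine open $U\subset\overline Z^\mu$ in which $\Sigma\cap U$ is closed. Since $U\times\mathbb A^1$ is affine, the universal $G$- and $T$-bundles on it have connections $\nabla$ along $\mathbb A^1$. We can arrange that over $\Sigma\cap U$ the $G$-connection preserves the saturated $B^-$-reduction: choose it there first, then extend.

Over $U[\epsilon]\times\mathbb A^1$, with $\epsilon^2=0$, keep the bundles and $\kappa$ fixed. Replace the Plücker maps $\sigma$ by
$$\sigma+\epsilon\nabla_{\partial_t}\sigma .$$
The Leibniz rule shows that the Plücker relations still hold. Away from the divisor and the marked points, the two reductions are transversal and canonically trivialize the data. So the deformation extends over $\infty$ and defines a vector field $\xi$ on $U$, vertical over $\mathbb C^n$. It has three properties.

(a) The ideal of zeros of $\sigma$ in $U\times\mathbb A^1$ is stable under $\xi-\partial_t$. Hence the flow of $\xi$ preserves the boundary and its complement.

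(b) On $\Sigma\cap U$, write $\sigma=g\sigma_0$, with $\sigma_0$ saturated and horizontal. The deformation is $(g+\epsilon\nabla_{\partial_t}g)\sigma_0$. So $\xi$ fixes the factor $Z^{\mu-\nu}$ and translates the factor $\mathrm{Conf}^\nu_\emptyset$.

(c) The pair $(\mathcal E,\kappa)$ is unchanged over $\mathbb A^1$. So the image of $\xi$ in $\mathfrak W_n$ is an infinitesimal regluing at $\infty$, by a loop $n$ depending on the point of $U$. This loop is the first-order change of the $B^-$-reduction near $\infty$. By (b), it vanishes on $\Sigma\cap U$.

Put $\tilde\xi=\xi+\chi(n)\partial_u$. By (c), its integral curves map into leaves, so $p^\dagger\mathcal F$ is locally constant along them. Near $\Sigma$, take a flow box for $\tilde\xi$. By (a), the embedding $\jmath$ is a product with the flow direction in this box. So $\jmath_*p^\dagger\mathcal F$ is also locally constant along $\tilde\xi$. By (b) and (c), on $\Sigma$ this vector field is the required translation, with $u$ fixed. ∎

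**Corollary 4.3.** *The functor $\Phi$ is conservative. It commutes with $*$-extension along locally closed semialgebraic inclusions $Y'\subset Y$.*

*Proof.* Conservativity can be checked at a point of $Y$. Choose $\mu$ maximal among the degrees of the dominant divisors $D$ with $\mathcal F|_{\mathfrak W_D}\neq0$. For each such $D$ of degree $\mu$, the preimage of $\mathfrak W_D$ in $Z^\mu$ is a point. So $\Phi_\mu(\mathcal F)$ is the direct sum of the corresponding nonzero complexes of $k$-modules.

For the second assertion use $H_*(Q)$. The functor $J_*$ commutes with $*$-extension, by Lemma 3.1 and §2.1. So does tensoring its values with $k_{\mathrm{Conf}(Q)}$. Indeed, by (5) the particles near the boundary of $Q$ locally contribute an external factor independent of $Y$. Finally $Q$ is bounded, so the resulting complex has proper support over $Y$. ∎

**Proposition 4.4.** *The functor $\Phi$ is t-exact on $\mathrm{DWhit}_k$.*

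*Proof.* Let $\mathcal M=J_?\mathcal F$ on a component of $\mathrm{Conf}$ with bounded poles. This is an affine space, contracted to its origin by dilations of $\mathbb C$. The complex $\mathcal M$ is monodromic for dilations, since this holds when $\mathcal F$ is one of the generators $\Delta_\lambda$.

Let $h$ be the sum of the coordinates of the particles. Then
$$H_?(Q)\simeq R\Gamma_c(\mathrm{Conf}(\operatorname{Re}t\ge0),\mathcal M)\simeq R\Gamma_c(\{\operatorname{Re}h\ge0\},\mathcal M).$$
The first isomorphism is excision. For the second, stratify the difference by the degree of the subdivisor in $\operatorname{Re}t<0$, and translate that subdivisor horizontally. The allowed translations again form a half-open interval.

By the contraction principle, the last complex is the costalk at the origin of the perverse-normalized vanishing cycles $\phi_h\mathcal M$. At any other divisor there is a cluster of particles away from $0$. Translating this cluster changes $h$ and, by (5), leaves $\mathcal M$ locally constant. So $\phi_h\mathcal M$ is supported at the origin.

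Since $\phi_h$ is t-exact, any bound on the perverse degrees of $\mathcal M$ is a bound on the degrees of $H_?(Q)$. As $\pi$ is affine, Artin vanishing makes $J_!$ left t-exact and $J_*$ right t-exact. Now apply Proposition 4.2. ∎

**Proposition 4.5.** *The $k$-module $\Phi_\mu(\Delta_\lambda)$ is projective of rank $\dim V_\lambda(\mu)$.*

*Proof.* Over $R$ it is a perfect complex, and it lies in degree zero after every base change to a field. So it is projective, and it remains to compute an Euler characteristic.

The stalk of $J_!\Delta_\lambda$ at $\mu\cdot0$ has Euler characteristic
$$a_{\lambda,\mu}=\int_{S^\lambda\cap S^{-,\mu}}\bigl(1_{\chi=0}-1_{\chi=1}\bigr),$$
where the integral is with respect to the compactly supported Euler characteristic. Loop rotation conjugated by $t^{-\rho}$ preserves both orbits and $\chi$. So we may integrate over its fixed points.

The fixed points in $S^\lambda$ form the open $N$-orbit in $t^{-\rho}Gt^{\lambda+\rho}\simeq G/B^-$. On this orbit, $\chi$ is a nondegenerate character of $N$. The orbit $S^{-,\mu}$ meets this flag variety only when $\mu+\rho=w(\lambda+\rho)$ for some Weyl group element $w$. The intersection is then the Schubert cell of $w$.

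Extend the integrand by zero to $G/B^-$. Its integral is zero along every fibre of the projection to $G/P_i^-$, for each minimal parabolic $P_i^-$. Indeed, such a fibre either misses the open orbit or meets it in an affine line on which $\chi$ is a coordinate. So the integrals over the cells of $w$ and $ws_i$ are opposite. The cell of the identity contributes $1$. Hence
$$a_\lambda:=\sum_\mu a_{\lambda,\mu}e^\mu=\sum_w(-1)^{\ell(w)}e^{w(\lambda+\rho)-\rho}.$$

By excision, $\Phi(\Delta_\lambda)=H_!([0,1))$. Stratify by the coefficients at $0$ and at the $m$ distinct occupied points of $(0,1)$. The strata are open $m$-simplices, so (5) gives the character
$$\sum_{m\ge0}(-1)^ma_\lambda(a_0-1)^m=a_\lambda/a_0 .$$
This is Weyl's character formula. ∎

## 5. The action of the quantum group

Fix isomorphisms $\Omega_!^{-\alpha_i}\simeq k[1]$, defined over $R$. An oriented open arc then determines a generator of the compactly supported cohomology of $\Omega_!^{-\alpha_i}$ on that arc. These generators have total degree zero, so permuting them introduces no Koszul signs.

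We define two natural operators on $\Phi$, over any base $Y$. Below, $w$ is a distinguished particle of weight $-\alpha_i$, and $z$ runs over the rest of the divisor.

**The operator $f_i$.** Enlarge $Q=[a,b)\times[c,d]$ to $Q'=[a,b')\times[c,d]$. Multiply a class in $H_!(Q)$ by the class of one particle $w$ in $(b,b')\times[c,d]$, with horizontal arcs oriented to the right. Use the branch $\arg(w-z)\in(-\pi/2,\pi/2)$. Then extend by zero to $\mathrm{Conf}(Q')$.

**The operator $e_i$.** Let $\partial$ be the open arc formed by the bottom, left and top sides of $Q$, oriented clockwise. Let $Q_0\subset Q\setminus\partial$ be a smaller box with the same right edge. Restrict a class to the closed subset $\mathrm{Conf}(Q_0)\times\{w\in\partial\}$. Then take the coefficient of the generator for $\partial$, using the branch $\arg(w-z)\in(0,2\pi)$.

Both constructions commute with the excision isomorphisms and with restriction in $Y$. The operators $f_i$ and $e_i$ have weights $-\alpha_i$ and $\alpha_i$.

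**Lemma 5.1.** $\ e_if_j-v^{\alpha_i\cdot\alpha_j}f_je_i=\delta_{ij}(1-K_i^{-2})$.

*Proof.* Let $m$ have weight $\mu$. The class $f_jm$ is extended by zero from the open set where exactly one particle, the new one, has real part $>b$, and none has real part $b$. Intersect this set with the closed set $\mathrm{Conf}(Q_0')\times\partial'$ that defines $e_i$ on $Q'$. The intersection has three open and closed parts.

1. The new particle lies in $Q_0'$. This gives $f_je_im$, except that the branch for the two distinguished particles must be increased by $\pi$. By (4), the contribution is $v^{\alpha_i\cdot\alpha_j}f_je_im$.
2. We have $i=j$, and the new particle lies on the top side. Orientations and branches agree, so the contribution is $m$.
3. We have $i=j$, and the new particle lies on the bottom side. The orientations are opposite, and the branch must be increased by $2\pi$. The contribution is $-v^{-2\alpha_i\cdot\mu}m$. ∎

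The next identity is standard; see [BM].

**Lemma 5.2.** *Let $L$ be as in Lemma 3.2, or its dual. Consider Borel–Moore homology, with coefficients in $L$, of the space of $n$ distinct unordered points in $[0,1]\times\mathbb R$. The cycle with one point on each of $n$ distinct vertical lines is a unit times $[n]_{v_i}!$ times the cycle with all $n$ points on one line.*

*Proof.* Suppose $a$ points already lie on one line. Slide the next line, carrying one point, onto it. The resulting chain identifies the original cycle with a sum of $a+1$ copies of the cycle with $a+1$ points on that line, one for each position of the new point.

Consecutive copies differ by an orientation sign and a half-twist, hence by the factor $v_i^{\pm2}$. Their sum is a unit times $[a+1]_{v_i}$. Induct on $a$. ∎

**Proposition 5.3.** *Let $k$ be a localization of $R$, and let $M\in\mathrm{Whit}_k$ have torsion-free $\Phi(M)$. Then*
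$$E_i=K_ie_i,\qquad F_i=\frac{f_i}{v_i-v_i^{-1}}$$
*define an action of $\dot U_{\mathbb K}$ on $\Phi(M)\otimes\mathbb K$, and $\Phi(M)$ is stable under $\dot U_k$.*

*Proof.* Lemma 5.1 becomes
$$[E_i,F_j]=\delta_{ij}\frac{K_i-K_i^{-1}}{v_i-v_i^{-1}}.$$
The space $\Phi(M)\otimes\mathbb K$ is finite-dimensional by Proposition 4.5, so the Serre relations follow. Indeed, for the adjoint action of the $i$-th quantum $\mathfrak{sl}_2$ on its endomorphisms, $F_j$ ($j\ne i$) times a suitable Cartan element is a highest weight vector of weight $-\langle\beta_i,\alpha_j\rangle$. By finite-dimensionality it is killed by $(\operatorname{ad}F_i)^{1-\langle\beta_i,\alpha_j\rangle}$. The argument for $E_j$ is symmetric.

*Divided powers of $E_i$.* Up to a unit on each weight space, $e_i^n$ is restriction to $\mathrm{Conf}(Q_0)\times\partial_1\times\dots\times\partial_n$, for nested arcs $\partial_1,\dots,\partial_n$. These arcs are parallel lines in a closed band $A\simeq[0,1]\times\mathbb R$ disjoint from $Q_0$. By (5), the restriction factors through
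$$H_!(Q_0)\otimes^L R\Gamma_c(\mathrm{Conf}_\emptyset^{-n\alpha_i}(A),\Omega_!).$$
Since $\Omega_!=j_!L[n]$, the map on the second factor is pairing with the Borel–Moore cycle $\partial_1\times\dots\times\partial_n$ in the space of distinct points. By Lemma 5.2, it is divisible by $[n]_{v_i}!$.

*Divided powers of $F_i$.* Put $A=(b,b')\times[c,d]$. Up to a unit, $f_i^nm$ is the extension by zero of $m\boxtimes\eta$. Here $\eta\in H^0_c(\mathrm{Conf}_\emptyset^{-n\alpha_i}(A),\Omega_!)$ is a product of $n$ one-particle classes supported on distinct vertical segments. By Proposition 4.2, we may test divisibility after applying $J_!\to J_*$.

Choose a strip $A'=[b_1,b_2]\times\mathbb R$ containing these segments, with $b<b_1<b_2<b'$. Since $\Omega_*=j_*L[n]$, Poincaré duality and restriction give
$$H_n^{BM}(\{n\text{ distinct points in }A'\},L)=H^0_{\mathrm{Conf}(A')}(\mathrm{Conf}_\emptyset^{-n\alpha_i},\Omega_*)\to H^0_c(\mathrm{Conf}_\emptyset^{-n\alpha_i}(A),\Omega_*).$$
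The last map exists because $A\cap A'$ is compact. By Lemma 3.2, the image of $\eta$ is a unit times $(v_i-v_i^{-1})^n$ times the image of the product of $n$ vertical lines. By Lemma 5.2, $f_i^nm$ is divisible by $(v_i-v_i^{-1})^n[n]_{v_i}!$. ∎

## 6. Fusion

Let $M_1,\dots,M_n\in\mathrm{DWhit}_k$. Using Lemma 2.1, form
$$\mathbb M=\mathcal F_\emptyset\boxdot M_1\boxdot\dots\boxdot M_n$$
over the space $U_n\subset\mathbb C^n$ of distinct points. This construction is symmetric in the factors. As in geometric Satake, we modify the symmetry by $(-1)^{|\lambda||\mu|}$ on the components of $t^\lambda$ and $t^\mu$. This cancels the Koszul sign from the shift in $p^\dagger$.

Let $j:Y\hookrightarrow\mathbb C^n$ be a locally closed, semialgebraic, contractible subset of $U_n$, stable under positive dilations. Let $\mathrm{Fus}_Y\in\mathrm{DWhit}_k$ be the $*$-restriction of $j_*(\mathbb M|_Y)$ to $x=0$.

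Let $Y_n$ be the set of purely imaginary configurations with $\operatorname{Im}x_1<\dots<\operatorname{Im}x_n$. The *fusion product* is
$$M_1\star\dots\star M_n=\mathrm{Fus}_{Y_n}.$$

**Proposition 6.1.** *There are natural isomorphisms*
$$\Phi(M_1\star\dots\star M_n)\simeq\Phi(M_1)\otimes^L\dots\otimes^L\Phi(M_n).$$
*For $n=2$, the operators $e_i$ and $f_i$ act by*
$$e_i\otimes K_i^{-1}+1\otimes e_i,\qquad f_i\otimes K_i^{-1}+1\otimes f_i.\tag{6}$$
*Thus $E_i$ and $F_i$ have the coproduct (1).*

*Proof.* Let $A_1\supset x$ and $A_2\ni y$ be disjoint regions. The extra data classified by the source of the map $a$ in §2.3 is local at $y$. So its pullback to the Zastava space factorizes over $\mathrm{Conf}(A_1)\times\mathrm{Conf}(A_2)$. By (Z2), so does the sheaf $\mathcal F*M$ on it. Base change and Künneth give
$$J_!(\mathcal F\boxdot M)\simeq\bigl(J_!\mathcal F\boxtimes J_!(\mathcal F_\emptyset\boxdot M)\bigr)\otimes\Psi.\tag{7}$$
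This is compatible with (5), again by uniqueness of equivariant structures.

If $y$ lies strictly above all the other marked points, excise down to two boxes, one above the other. Use the branch $\arg(z_{\rm upper}-z_{\rm lower})\in(0,\pi)$. Then (7) gives
$$\Phi(\mathcal F\boxdot M)\simeq\Phi(\mathcal F)\otimes^L\Phi(M).\tag{8}$$

By (5), (7) and translation invariance, $J_!\mathbb M$ is locally constant on the strata defined by coincidences of points. Small motions of the marked points extend to isotopies supported inside $Q$. So $\Phi(\mathbb M)$ is locally constant on $U_n$. By Corollary 4.3, $\Phi(\mathrm{Fus}_Y)$ is its stalk at any point of $Y$, compatibly with $e_i$ and $f_i$. Together with (8), this proves the first assertion.

Take $m_1\otimes m_2$ of weights $\mu_1,\mu_2$, with the first box below the second. For $f_i$, the new particle lies in one of the two enlarged boxes. In the upper box the branches agree, giving $m_1\otimes f_im_2$. In the lower box, its branch relative to the upper divisor must be increased by $\pi$. This gives $v^{-\alpha_i\cdot\mu_2}f_im_1\otimes m_2$.

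For $e_i$, add to $\partial$ a horizontal line between the two boxes. In the resulting graph, $\partial=\partial_1+\partial_2$ as Borel–Moore cycles, where $\partial_l$ surrounds the $l$-th box. The branch $\arg(w-z)\in(0,2\pi)$ is defined on the whole graph. The arc $\partial_2$ contributes $m_1\otimes e_im_2$. On $\partial_1$, the branch relative to the upper divisor must again be increased by $\pi$. This gives $v^{-\alpha_i\cdot\mu_2}e_im_1\otimes m_2$. ∎

**Associativity and unit.** Over $\operatorname{Im}x_1\le\operatorname{Im}x_2<\operatorname{Im}x_3$, adjunction gives a map
$$\bigl(j_*(\mathcal F_\emptyset\boxdot M_1\boxdot M_2)|_{Y_2}\bigr)\boxdot M_3\to j_*(\mathbb M|_{Y_3}).$$
It is an isomorphism by (8) and Corollary 4.3. So on the face $x_1=x_2$, the target is the external product of $M_1\star M_2$ and $M_3$.

Restriction to this face gives a map $M_1\star M_2\star M_3\to(M_1\star M_2)\star M_3$. Under $\Phi$ it is the identity of the triple tensor product, so it is an isomorphism. The other face is treated symmetrically. This defines the associativity constraint, and $\Phi$ takes it to the usual one. The unit is $\Delta_0$, since $\mathcal F\boxdot\Delta_0=\mathcal F$.

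**Braiding.** The cone $Y=\{x_1\neq x_2,\ \operatorname{Re}(x_2-x_1)\ge0\}$ contains $Y_2$ and its flip. The two restriction maps
$$M_1\star M_2\leftarrow\mathrm{Fus}_Y\to M_2\star M_1$$
become isomorphisms under $\Phi$, so they are isomorphisms. They define the braiding $b$. Under $\Phi$, it is parallel transport along a clockwise half-turn.

**Proposition 6.2.** *The category $\mathrm{Whit}_{\mathbb K}$ is semisimple, with $\Phi(\Delta_\lambda)=V_\lambda$. Over $\mathbb K$, the map $\Phi(b)$ is the braiding (2).*

*Proof.* By Propositions 4.5 and 5.3, $\Phi(\Delta_\lambda)=V_\lambda$. Since $\Phi$ is exact and faithful, $\Delta_\lambda$ is simple. Verdier duality, which inverts $v$, shows that $\nabla_\lambda$ is simple too. So $\Delta_\lambda=\nabla_\lambda$, and (3) gives semisimplicity.

We may therefore take $M_1=\Delta_\lambda$. During the half-turn, $x_1$ passes to the left of $x_2$. So there is a continuously moving thin box $Q_2$ around $x_2$ that reaches the right edge and avoids $x_1$. Restriction to the closed subset $\lambda\cdot x_1+\mathrm{Conf}(Q_2)$ is a morphism of local systems along the path. At the two endpoints it is the projection $\mathrm{pr}_\lambda$ of $V_\lambda$ onto its highest weight line, tensored with the identity.

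The continuous branch $\arg(z-x_1)$ starts in $(0,\pi)$ and ends in $(-\pi,0)$. At the end it must be increased by $\pi$. So for $m_2$ of weight $\mu$, (4) gives
$$(1\otimes\mathrm{pr}_\lambda)\,\Phi(b)(m_1\otimes m_2)=v^{\lambda\cdot\mu}\,m_2\otimes\mathrm{pr}_\lambda(m_1).$$
The braiding (2) satisfies the same identity. Both maps are $\dot U_{\mathbb K}$-linear. So the image of their difference is a submodule of $\Phi(M_2)\otimes V_\lambda$ killed by $1\otimes\mathrm{pr}_\lambda$.

Such a submodule is zero. Otherwise, choose a maximal weight $\eta$ of $V_\lambda$ in which one of its vectors has a nonzero component. Then $\eta\ne\lambda$. By (1) and the simplicity of $V_\lambda$, some $E_i$ produces a nonzero component in weight $\eta+\alpha_i$, a contradiction. ∎

## 7. Proof of the theorem

### 7.1. Two orders in one algebra

Let $\Pi\subset\Lambda^+$ be finite and downward closed. Let $\mathrm{Whit}_k(\Pi)$ consist of the objects whose restrictions to $\mathfrak W_\lambda$ vanish for $\lambda\notin\Pi$.

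**Lemma 7.1.** *There is an $R$-subalgebra $\mathbf B(\Pi)\subset\prod_{\lambda\in\Pi}\mathrm{End}(V_\lambda)$, finitely generated and projective over $R$ and of full rank, such that $\Phi$ identifies $\mathrm{Whit}_k(\Pi)$ with finitely generated $\mathbf B(\Pi)_k$-modules for every $k$. Moreover $\mathrm{DWhit}_k=D^b(\mathrm{Whit}_k)$.*

*Proof.* Following [BGS, §3.2], we construct $P\in\mathrm{Whit}_R(\Pi)$ with three properties:

* it is filtered by standard objects;
* it surjects onto $\Delta_\mu$ for each $\mu\in\Pi$;
* $\mathrm{Hom}(P,\Delta_\mu[m])=0$ for $m>0$ and $\mu\in\Pi$.

By dévissage along the strata, the last property gives $\mathrm{Hom}(P,M[m])=0$ for $m>0$ and all $M\in\mathrm{Whit}_R(\Pi)$.

Let $\lambda\in\Pi$ be maximal, and let $P'$ be such an object for $\Pi\setminus\{\lambda\}$. We have $R\mathrm{Hom}(P',\nabla_\lambda)=0$. The cone of $\Delta_\lambda\to\nabla_\lambda$ is supported on $\Pi\setminus\{\lambda\}$ and lies in degrees $-1,0$. Hence $\mathrm{Hom}(P',\Delta_\lambda[m])=0$ for $m\ge2$. Choose an extension
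$$0\to\Delta_\lambda^{\oplus l}\to P''\to P'\to0$$
whose components generate $\mathrm{Ext}^1(P',\Delta_\lambda)$. The long exact sequences show that $P=P''\oplus\Delta_\lambda$ has the three properties.

By (3) and dévissage, $R\mathrm{Hom}$ is perfect and commutes with base change. The complex $R\mathrm{Hom}(P,\Delta_\mu)$ lies in degree zero, and has no negative cohomology after base change to any field. So it is a projective module. Consequently $\mathbf A=\mathrm{End}(P)$ is finite projective over $R$, and $P_k$ is a projective generator of $\mathrm{Whit}_k(\Pi)$ with endomorphism ring $\mathbf A_k$. The vanishing of higher Homs from $P_k$ gives the derived assertion.

Since $\Phi$ is exact and faithful, it equals $\mathrm{Hom}(P,-)\otimes_{\mathbf A}\Phi(P)$, and $\Phi(P)$ is a finitely generated projective generator over $\mathbf A$. Put $\mathbf B(\Pi)=\mathrm{End}_{\mathbf A}(\Phi(P))$. Morita equivalence commutes with base change, and Proposition 6.2 identifies $\mathbf B(\Pi)_{\mathbb K}$. ∎

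Let $\mathbf S(\Pi)$ be the image of $\dot U$ in $\prod_{\lambda\in\Pi}\mathrm{End}(V_\lambda)$. Proposition 5.3, applied to $P$, gives
$$\mathbf S(\Pi)\subset\mathbf B(\Pi).$$

We use three facts about quantum groups.

* **(Q1)** $\mathbf S(\Pi)$ is finite free over $R$. Indeed, the kernel of $\dot U\to\mathbf S(\Pi)$ is spanned by part of the canonical basis [Lu, §29.2].
* **(Q2)** Every object of $\mathrm{Rep}_k$ is an $\mathbf S(\Pi)_k$-module for large $\Pi$. Indeed, it is a quotient of a finite sum of tensor products of a lowest weight and a highest weight Weyl module [Lu, 31.2.7]. These are base changes of lattices over $R$.
* **(Q3)** If $\mathbb F$ is the residue field of a height one prime of $R$, then $\mathrm{Rep}_{\mathbb F}$ contains a simple projective object.

To see (Q3), suppose first that $v$ is a root of unity in $\mathbb F$. Then the prime is cyclotomic, so $\mathbb F$ has characteristic zero. For a simply connected group in characteristic zero, the simple Steinberg module is projective at a root of unity of *any* order [Ne, first theorem of the introduction]. This applies because $\check G$ is simply connected, and it descends from $\overline{\mathbb F}$ to $\mathbb F$.

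If $v$ is not a root of unity in $\mathbb F$, the trivial module works. The quantum Casimir operator is defined over $R$, and acts on a module of highest weight $\lambda$ by $v^{\lambda\cdot(\lambda+2\rho)}$ [Lu, §§6.1, 24.1]. It therefore splits off the modules whose only weight is $0$, and these are sums of trivial modules.

### 7.2. The orders coincide

**Proposition 7.2.** $\mathbf S(\Pi)=\mathbf B(\Pi)$.

*Proof.* Both are finite projective modules of the same rank over the normal domain $R$. So it suffices to prove equality over the localization $O$ at each height one prime. Let $\mathbb F$ be its residue field.

A *lattice* is an object of $\mathrm{Rep}_O$ that is free over $O$. Call it *geometric* if it is isomorphic to $\Phi(M)$ for some $M\in\mathrm{Whit}_O$. Equivalently, it is stable under $\mathbf B(\Pi)_O$ whenever $\Pi$ contains the highest weights of its generic fibre. Geometric lattices have the following properties.

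1. Every $V_\lambda$ contains one, namely $\Phi(\Delta_\lambda)$.
2. They are closed under direct sums and torsion-free quotients, since $\dot U_{\mathbb K}$-linear maps are $\mathbf B(\Pi)_{\mathbb K}$-linear.
3. They are closed under tensor products. By Proposition 6.1, $\Phi(M\star M')=\Phi(M)\otimes\Phi(M')$ lies in degree zero. So $M\star M'$ is perverse, because $\Phi$ is t-exact and conservative. The isomorphism respects $E_i$ and $F_i$, and hence their divided powers.

We show that every lattice is geometric.

Let $\mathrm{St}\in\mathrm{Rep}_{\mathbb F}$ be simple and projective, of highest weight $\lambda_0$. The surjection onto it from the Weyl module splits. The Weyl module is generated by its highest weight line, so this surjection is an isomorphism. Comparing characters, *every* lattice in $V_{\lambda_0}$ reduces to $\mathrm{St}$. By property 1, there is thus a geometric lattice $L_0$ with reduction $\mathrm{St}$.

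For any geometric lattice $L'$, the lattice $L_0\otimes L'$ is geometric by property 3. Its reduction $\mathrm{St}\otimes L'_{\mathbb F}$ is projective, because $\mathrm{Rep}_{\mathbb F}$ is rigid. A lattice over an $O$-order is projective if its reduction is. So $L_0\otimes L'$ is projective over $\mathbf S(\Pi')_O$ for all large $\Pi'$, and hence projective in $\mathrm{Rep}_O$ by (Q2).

Let $C\in\mathrm{Rep}_{\mathbb F}$ be simple. The functor $X\mapsto\mathrm{Hom}(\mathrm{St}\otimes X,C)$ is exact, since all the modules $\mathrm{St}\otimes X$ are projective. It is nonzero on the tensor product of the appropriate dual of $\mathrm{St}$ with $C$. So it is nonzero on some simple module, say of highest weight $\lambda$. That simple module is a composition factor of the reduction of any lattice in $V_\lambda$. By property 1, some geometric projective $L_0\otimes L'$ therefore surjects onto $C$.

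Now let $L$ be any lattice. The images of geometric projectives generate $L$. Otherwise the quotient by these images has a simple quotient $C$, and lifting a surjection $L_0\otimes L'\to C$ to $L$ gives a contradiction. By property 2, $L$ is geometric.

Apply this to $L=\mathbf S(\Pi)_O$. It contains $1$ and is stable under left multiplication by $\mathbf B(\Pi)_O$. So the two orders are equal. ∎

### 7.3. Conclusion

Lemma 7.1, Proposition 7.2 and (Q2) show that $\Phi:\mathrm{Whit}_k\to\mathrm{Rep}_k$ is an equivalence for every $k$, compatible with extension of scalars. They also give the derived statement.

For $\Pi=\{\mu\in\Lambda^+:\mu\le\lambda\}$, the object $\Delta_\lambda$ represents $\Phi_\lambda$ on $\mathrm{Whit}_k(\Pi)$. The Weyl module represents the $\lambda$-weight space on $\mathbf S(\Pi)_k$-modules. So they correspond. Likewise, $\nabla_\lambda$ and the dual Weyl module both represent the dual of that weight space.

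By Proposition 6.1, fusion is right t-exact. So ${}^pH^0(M\star M')$ defines a right exact product on $\mathrm{Whit}_k$, which inherits the constraints of §6. When $k$ is a field, no truncation is needed. There is a natural isomorphism
$$\Phi({}^pH^0(M\star M'))\simeq\Phi(M)\otimes_k\Phi(M').$$
It remains to check that this is $\dot U_k$-linear and takes $b$ to the braiding (2).

For the projective objects $P$ over $R$, all the modules involved are torsion-free. So both statements follow from Propositions 6.1 and 6.2 over $\mathbb K$. They hold for the objects $P_k$ by base change. They then hold for all objects by naturality, since every object is a quotient of a sum of such $P_k$.

The pentagon, unit and hexagon identities hold in $\mathrm{Whit}_k$ because they hold after applying the faithful functor $\Phi$. This proves the Theorem. ∎

**Proof of the Corollary.** By [Ga3, Ra], the category $\mathrm{Whit}_x^c$ is equivalent to the category of twisted $(I,\chi)$-equivariant D-modules on $\mathrm{Gr}_G$. This is the D-module form of Lemma 2.1. Fourier transform in $u$ identifies the latter category with its Kirillov model [Ga3, §1.6].

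The group $I\rtimes\mathbb G_m$ has finitely many orbits on each bounded part of $\mathrm{Gr}_G\times\mathbb C$. So its coherent twisted equivariant D-modules are regular holonomic. The Riemann–Hilbert correspondence thus identifies the finite-length part of $\mathrm{Whit}^c_x$ with $\mathrm{Whit}_{\mathbb C}$ at $v=e^{\pm2\pi ic}$. The sign does not affect the abelian category $\mathrm{Rep}_{\mathbb C}$, by the bar involution of $\dot U$. Now apply the Theorem. ∎

## References

[ABBGM] S. Arkhipov, R. Bezrukavnikov, A. Braverman, D. Gaitsgory, I. Mirković, *Modules over the small quantum group and semi-infinite flag manifold*, Transform. Groups 10 (2005).

[BFS] R. Bezrukavnikov, M. Finkelberg, V. Schechtman, *Factorizable sheaves and quantum groups*, Lecture Notes in Math. 1691 (1998).

[BG] A. Braverman, D. Gaitsgory, *Geometric Eisenstein series*, Invent. Math. 150 (2002).

[BGMRR] R. Bezrukavnikov, D. Gaitsgory, I. Mirković, S. Riche, L. Rider, *An Iwahori–Whittaker model for the Satake category*, J. Éc. polytech. Math. 6 (2019).

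[BGS] A. Beilinson, V. Ginzburg, W. Soergel, *Koszul duality patterns in representation theory*, J. Amer. Math. Soc. 9 (1996).

[BM] S. Bigelow, J. Martel, *Quantum groups from homologies of configuration spaces*, arXiv:2405.06982.

[CDR] J. Campbell, G. Dhillon, S. Raskin, *Fundamental local equivalences in quantum geometric Langlands*, Compos. Math. 157 (2021).

[DLYZ] G. Dhillon, Y. W. Li, Z. Yun, X. Zhu, *Endoscopy for metaplectic affine Hecke categories*, arXiv:2507.16667.

[FGV] E. Frenkel, D. Gaitsgory, K. Vilonen, *Whittaker patterns in the geometry of moduli spaces of bundles on curves*, Ann. of Math. 153 (2001).

[FW] G. Felder, C. Wieczerkowski, *Topological representations of the quantum group $U_q(sl_2)$*, Comm. Math. Phys. 138 (1991).

[Ga1] D. Gaitsgory, *Twisted Whittaker model and factorizable sheaves*, Selecta Math. 13 (2008); arXiv:0705.4571.

[Ga2] D. Gaitsgory, *On factorization algebras arising in the quantum geometric Langlands theory*, arXiv:1909.09775.

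[Ga3] D. Gaitsgory, *The local and global versions of the Whittaker category*, Pure Appl. Math. Q. 16 (2020).

[GL] D. Gaitsgory, S. Lysenko, *Metaplectic Whittaker category and quantum groups: the "small" FLE*, arXiv:1903.02279.

[KS] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[Lu] G. Lusztig, *Introduction to quantum groups*, Birkhäuser, 1993.

[Ly] S. Lysenko, *Twisted Whittaker models for metaplectic groups*, arXiv:1509.02433.

[MV] I. Mirković, K. Vilonen, *Geometric Langlands duality and representations of algebraic groups over commutative rings*, Ann. of Math. 166 (2007).

[Ne] C. Negron, *Revisiting the Steinberg representation at arbitrary roots of 1*, arXiv:2306.14453.

[Ra] S. Raskin, *W-algebras and Whittaker categories*, Selecta Math. 27 (2021).

[Sa] C. Sandvik, *A Betti geometric Casselman–Shalika equivalence*, arXiv:2604.01423.

[Ya] R. Yang, *Twisted Whittaker category on affine flags and the category of representations of the mixed quantum group*, arXiv:2104.09848.
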